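\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Trop}{\operatorname{Trop}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\ns}{{}^{*}}

\title{Exponential-algebraic closedness\\ of varieties with ample fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a variety $V$ in $\C^n\times(\C^*)^n$, Zilber's exponential-algebraic closedness conjecture predicts when $V$ meets the graph of the exponential map. We prove the conjecture, in every dimension, when the generic fibre of $V$ over $\C^n$ is ample in a tropical sense. The projection of $V$ to $\C^n$ can be any free variety. As a consequence, a general system of $d$ exponential polynomial equations with full-dimensional Newton polytopes has a Zariski dense set of solutions on every free variety of dimension $d$. The proof uses the algebraicity of the holomorphic closure of a semialgebraic set. The conjecture for arbitrary fibres is not settled here.
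\end{abstract}

\section{Introduction}

Given an irreducible algebraic subvariety $V$ of $\C^n\times T$, where $T=(\C^*)^n$, one would like to read off from its geometry whether it meets the graph $\G=\{(z,e^z)\}$ of the coordinatewise exponential. The \emph{exponential-algebraic closedness conjecture} of Zilber \cite{Z2} says that it does if $V$ is free and rotund. \emph{Free} means that the projection of $V$ to $\C^n$ lies in no translate of a proper rational subspace, and its projection to $T$ in no translate of a proper subtorus. \emph{Rotund} means that, for every rational subspace $B$, the image of $V$ in $(\C^n/B)\times(T/\exp B)$ has dimension at least $n-\dim B$. By a theorem of Bays and Kirby \cite{BK}, the conjecture implies that the complex exponential field is quasiminimal. Both statements are open (see, e.g., \cite{De}).

As is customary, we assume that $\dim V=n$. Throughout, $X\subset\C^n$ is the Zariski closure of the projection of $V$, and $d=\dim X$. We call $X$ \emph{free} if no nontrivial integer combination of the coordinates is constant on it. The conjecture is known when $d=n$, by Brownawell and Masser \cite{BM} (see also \cite{DFT,AKM}), and when $d=1$, by Mantova and Masser \cite{MM}. In the range $1<d<n$, the strongest result we know is that of Gallinaro \cite{Ga}, which extends work of Zilber \cite{Z1}. It requires $V$ to be a product $X\times W$ with $X$ \emph{linear}. In the present paper $d$ and $X$ are arbitrary, and $V$ need not be a product. We impose instead a positivity condition on the fibres.

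For generic $x\in X$, the fibre $V_x\subset T$ has pure dimension $n-d$. Its tropicalization is a fan $\Sigma\subset\R^n$ independent of $x$. Given polytopes $P_1,\dots,P_d$ in $\R^n$, let $\Sigma(P_1,\dots,P_d)$ be the fan whose maximal cones are the outer normal cones of those $d$-dimensional faces $G_1+\dots+G_d$ of $P_1+\dots+P_d$ for which $G_1,\dots,G_d$ have positive mixed volume. For lattice polytopes, this is the tropicalization of a general complete intersection with Newton polytopes $P_j$ \cite[\S4.6]{MS}. We say that $V$ has \emph{ample fibres} if the support of $\Sigma$ contains that of $\Sigma(P_1,\dots,P_d)$, for some $n$-dimensional polytopes $P_j$. Our main result is the following.

\begin{theorem}\label{thm:main}
If $X$ is free and $V$ has ample fibres, then $V\cap\G$ is Zariski dense in $V$.
\end{theorem}

The fibres are automatically ample when $d=n$. Here are two further cases.

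\begin{corollary}\label{cor:cases}
Let $X$ be free. Then $V\cap\G$ is Zariski dense in $V$ if either of the following holds for generic $x\in X$:
\begin{itemize}
\item[(i)] The closure of $V_x$ in $\PP^n$ meets no coordinate subspace of dimension $d-1$.
\item[(ii)] $V_x$ is a curve on which no nontrivial character of $T$ is locally constant.
\end{itemize}
In particular, the conjecture holds for every free product $X\times W$ in which $W$ is a curve.
\end{corollary}

Condition (i) holds for a general projective translate of any subvariety of codimension $d$. In terms of equations, we get an existence theorem of Bernstein type.

\begin{corollary}\label{cor:systems}
Let $A_1,\dots,A_d$ be finite subsets of $\Z^n$ with $n$-dimensional convex hulls. There is a dense Zariski open set $\mathcal U\subset\prod_j\C^{A_j}$ with the following property. Let $p=(p_1,\dots,p_n)\colon\C^d\to\C^n$ be a polynomial map of generic rank $d$, such that no nontrivial integer combination of the $p_i$ is constant. Let $a_{jm}$ be polynomials such that $(a_{jm}(t))\in\mathcal U$ for some $t$. Then the solutions of
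\[
\sum_{m\in A_j}a_{jm}(t)\,e^{\langle m,p(t)\rangle}=0,\qquad j=1,\dots,d,
\]
are Zariski dense in $\C^d$. The same holds with $\C^d$ replaced by any irreducible affine variety of dimension $d$.
\end{corollary}
\medskip

The proofs pass through a real object at infinity. Let $X_0$ be an irreducible component of the cone at infinity $\lim_{R\to\infty}X/R$. It is an algebraic cone of dimension $d$. Call a maximal cone $\tau$ of $\Sigma$ \emph{transversal} to a complex subspace $L$ if $L$ is a complement of the complex span of $\tau$. The \emph{real locus} $Y(X_0,\Sigma)$ is the set of regular points $p$ of $X_0$ such that $\re p$ lies in a maximal cone transversal to $T_pX_0$. This set is semialgebraic.

Adamus and Randriambololona \cite{AR} showed that the holomorphic closure of a semialgebraic set is algebraic in nature. For us, this turns a global statement, the Zariski density of the real locus, into a local one: the locus contains a totally real manifold of dimension $d$. Along that manifold, the tangent space of $X_0$ is defined over $\R$ modulo the span of a cone of $\Sigma$. Questions of complex transversality then become questions of real convex geometry. This principle is proved in Section~\ref{sec:real}, and it is used in both halves of the proof of Theorem~\ref{thm:main}, which are the following.

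\begin{proposition}\label{prop:dense}
Let $X_0\subset\C^n$ be an irreducible algebraic cone of dimension $d\geq1$, and let $P_1,\dots,P_d$ be $n$-dimensional polytopes. Then $Y(X_0,\Sigma(P_1,\dots,P_d))$ is Zariski dense in $X_0$.
\end{proposition}

\begin{theorem}\label{thm:lift}
Suppose that $X$ is free, and that $Y(X_0,\Sigma)$ is Zariski dense in some component $X_0$ of the cone at infinity of $X$. Then $V\cap\G$ is Zariski dense in $V$.
\end{theorem}

We prove Proposition~\ref{prop:dense} in Section~\ref{sec:real}, and Theorem~\ref{thm:lift} in Section~\ref{sec:lift}, after two tropical lemmas in Section~\ref{sec:trop}. Theorem~\ref{thm:lift} does not assume ampleness. Nor does it assume that $X_0$ is free, which fails already for a parabola. Its proof reduces, in a limit, to Gallinaro's theorem. The last section contains the applications.

\begin{remark}
We fall short of the full conjecture, and obtain nothing about quasiminimality. The hypothesis of Theorem~\ref{thm:lift} can fail for free rotund varieties. For example, if $V=\{z_2=z_1^2,\ w_1=z_1\}$, then both $X_0$ and $\Sigma$ lie along the second axis, and the real locus is empty.
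\end{remark}

The tools come from several fields, so we collect them in the next section.

\section{Preliminaries}\label{sec:prelim}

For a cone or real subspace $\rho\subset\R^n$, we write $\rho_\R$ and $\rho_\C$ for its real and complex spans. Maximal cones of a fan, and maximal polyhedra of a polyhedral set, are called \emph{facets}. The \emph{star} $\Sigma_\rho$ of a cone $\rho\in\Sigma$ consists of the cones $\tau+\rho_\R$ with $\tau\supset\rho$.

\subsection{Holomorphic closure}

The \emph{holomorphic closure} of a set at a point is the smallest complex-analytic germ that contains the germ of the set. For a totally real, real-analytic manifold of dimension $e$, it is a complex manifold of dimension $e$. Every semialgebraic set is a finite disjoint union of connected semialgebraic real-analytic manifolds \cite{BCR}.

\begin{theorem}[{\cite[\S4.2]{AR}}]\label{thm:AR}
Let $S\subset\C^n$ be a connected semialgebraic real-analytic manifold. At every point of $S$, the holomorphic closure of $S$ is a union of irreducible components of the germ of its complex Zariski closure.
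\end{theorem}

\subsection{Tropicalization}

For a subvariety $W$ of a torus, over any field of characteristic zero, let $\Sigma(W)$ be its tropicalization for the trivial valuation. If $W$ has pure dimension $m$, then $\Sigma(W)$ is a rational fan of pure dimension $m$, balanced with positive weights. Its formation commutes with monomial maps.

Let $K$ be an algebraically closed field with a nontrivial valuation of residue characteristic zero. We write valuations logarithmically, so that $v(a+b)\leq\max(v(a),v(b))$. Our value groups $\Gamma$ will be ordered real vector spaces. A \emph{polyhedron} in $\Gamma^n$ is given by finitely many weak linear inequalities, with real coefficients and with constants in $\Gamma$. For $Z\subset(K^*)^n$ of pure dimension $m$, put $\Trop Z=v(Z)$. Let $\red Z$ be the set of residues of the points $w\in Z$ with $v(w)=0$. We use the following facts.

\begin{enumerate}
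\item[(T1)] $\Trop Z$ is a finite union of $m$-dimensional polyhedra with rational slopes, whose recession cones make up $\Sigma(Z)$. If $Z$ is defined over a trivially valued subfield, then $\Trop Z$ is the set of $\Gamma$-points of $\Sigma(Z)$.
\item[(T2)] If $v(g)\in\Trop Z$, then $\red(g^{-1}Z)$ is a variety of pure dimension $m$, and $\Trop Z$ coincides near $v(g)$ with $v(g)+\Sigma(\red(g^{-1}Z))$. The latter fan is the \emph{local fan} at $v(g)$.
\item[(T3)] The theory of such valued fields is complete, and has quantifier elimination in the language with sorts for $K$ and $\Gamma$ \cite[Thm.~2.1.1]{HHM}.
\end{enumerate}
For real valuations, (T1) and (T2) are in \cite[Ch.~3]{MS}. For varieties of bounded degree they are first-order statements, so they hold in general by (T3).

\subsection{Infinitely large numbers}

We work in ultrapowers $\ns\R\subset\ns\C$, and use the transfer principle. The symbol $O(a)$ stands for a quantity bounded by a standard multiple of $|a|$. We write $o(a)$ for an infinitesimal multiple of $a$, and $a\approx b$ for $a-b=o(1)$.

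Fix an infinite $R>0$. Let $H_0\subset H_1$ be the convex subgroups of $\ns\R$ consisting of the numbers $O(1)$ and $O(\log R)$. Then $v_i=\log|\cdot|\bmod H_i$ is a valuation on $\ns\C$, and we denote its reduction by $\red_i$. The residue map of $v_0$ is the standard part. The residue field of $v_1$ carries a valuation induced by $v_0$, with value group $H_1/H_0$. Applying $\red_1$ and then reducing by this valuation gives $\red_0$.

\subsection{Exponential sums}

\begin{theorem}[Gallinaro]\label{thm:Gal}
Let $L\subset\C^k$ be a linear subspace contained in no proper rational subspace. Let $W\subset(\C^*)^k$ be a variety of pure dimension $k-\dim L$. If some facet of $\Sigma(W)$ is transversal to $L$, then the set $\{\zeta\in L:e^\zeta\in W\}$ has an isolated point.
\end{theorem}

This is the main theorem of \cite{Ga}, in the following form. Choose a component $W_1$ of $W$ whose fan has a transversal facet. Then $L\times W_1$ is rotund, because tropicalization commutes with monomial maps. By \cite[\S3]{Ga}, which relies on \cite{Ki}, the map $(\zeta,w)\mapsto we^{-\zeta}$ is open on $L\times W^\circ$, for a dense Zariski open $W^\circ\subset W_1$. It thus has discrete fibres there. Shrink $W^\circ$ so that it avoids the other components of $W$. The Rabinowitsch trick, applied as in \cite[\S3]{Ga}, gives a solution with $e^\zeta\in W^\circ$.

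\section{The real locus of a cone}\label{sec:real}

In this section $X_0\subset\C^n$ is an irreducible algebraic cone of dimension $d\geq1$.

\begin{lemma}\label{lem:real}
Let $\rho\subset\R^n$ be a cone. Let $Y$ be a Zariski dense semialgebraic set of regular points of $X_0$, such that $\re p\in\rho$ and $T_pX_0\cap\rho_\C=0$ for all $p\in Y$. Then $Y$ contains a real-analytic manifold $S$ with the following properties.
\begin{itemize}
\item[(i)] No countable union of proper algebraic subsets of $X_0$ contains $S$.
\item[(ii)] For $p\in S$, the spaces $L=T_pX_0$ and $M=T_pS$ satisfy $L=M\oplus iM$ and $\re M\subset\rho_\R$.
\item[(iii)] If $Q$ is a real subspace with $\re M\subset Q\subset\rho_\R$, and $E=Q+\re L$, then
\begin{equation}\label{eq:real}
E_\C=Q_\C\oplus L .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Partition $Y$ into finitely many connected semialgebraic real-analytic manifolds. One of them, $S$, is Zariski dense in $X_0$. By Theorem~\ref{thm:AR}, its holomorphic closure at each of its points is the whole smooth germ of $X_0$. Hence every proper algebraic subset of $X_0$ is nowhere dense in $S$, and (i) follows from Baire's theorem.

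The projection to $\C^n/\rho_\C$ is an immersion of $X_0$ along $S$, and it maps $S$ into the imaginary subspace. So $S$ is totally real, and its real dimension equals the dimension $d$ of its holomorphic closure. This gives (ii). Finally, $E=Q+\im M$, so $\dim E\leq\dim Q+d$. Since $E_\C$ contains the direct sum $Q_\C\oplus L$, we get (iii).
\end{proof}

We will use \eqref{eq:real} as follows. If a real subspace $N$ contains $Q$, then $N_\C+L$ is the complexification of $N+E$. Thus transversality to $L$ can be tested with the real subspace $E$.

\subsubsection*{Proof of Proposition~\ref{prop:dense}}

Translate the polytopes so that each has $0$ in its interior. The functions $h_j(x)=\max_{m\in P_j}\langle m,\re x\rangle$ are plurisubharmonic, and $h_j\geq\kappa|\re x|$ for some $\kappa>0$. Consider the Bedford--Taylor measure
\[
\mu=dd^ch_1\wedge\dots\wedge dd^ch_d
\]
on $X_0$, defined on a resolution of singularities. It puts no mass on proper algebraic subsets \cite{BT}. On linear spaces, such measures go back to Kazarnovskii's work on exponential sums \cite{Ka}.

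We first show that $\mu\neq0$. The function
\[
\psi(x)=\tfrac{\kappa}{3}\bigl(\tfrac12-|\im x|^2+2|\re x|^2\bigr)
\]
is strictly plurisubharmonic. On the unit sphere, $\psi=\kappa|\re x|^2-\kappa/6<h_j$. On the other hand, $\psi(0)>0=h_j(0)$. So $\max(h_j,\psi)$ equals $h_j$ near the sphere, and equals $\psi$ near $0$. By Stokes' theorem, replacing the $h_j$ by these maxima does not change the mass of $\mu$ in the unit ball. That mass is therefore positive.

Let $\rho$ be a cone of the normal fan of $P_1+\dots+P_d$. Let $G=G_1+\dots+G_d$ be the corresponding face, and let $U_j$ be the direction space of $G_j$. We view $U_j$ as a space of linear forms, so that $\sum_jU_j=\rho^\perp$. Let $X^*$ be the dense Zariski open set of regular points of $X_0$ at which, for every $\rho$ and every $J\subset\{1,\dots,d\}$, the rank of $\sum_{j\in J}U_j$ on the tangent space is maximal. For some $\rho$, which we now fix, the set
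\[
Y=\{p\in X^*:\re p\text{ lies in the relative interior of }\rho\}
\]
has positive measure. It is then Zariski dense.

Near a point of $Y$, the function $h_j$ is the sum of a pluriharmonic function and a function of the forms in $U_j$. Suppose that $\sum_{j\in J}U_j$ had rank less than $|J|$ on $X^*$. Then $\bigwedge_{j\in J}dd^ch_j$ would be locally pulled back from a manifold of dimension less than $|J|$, and $\mu$ would vanish near $Y$. So the rank is at least $|J|$, for every $J$. By Rado's theorem on independent transversals, for each $p\in Y$ there are forms $m_j\in U_j$ that are linearly independent on $T_pX_0$. In particular $T_pX_0\cap\rho_\C=0$, and Lemma~\ref{lem:real} gives a Zariski dense manifold $S\subset Y$.

Let $p\in S$, $L=T_pX_0$ and $E=\rho_\R+\re L$. By \eqref{eq:real}, $E/\rho_\R$ has dimension $d$. Translate each $G_j$ into $U_j$, and let $\lambda\colon\rho^\perp\to(E/\rho_\R)^*$ be the restriction map. The $\lambda m_j$ are independent, so the polytopes $\lambda G_1,\dots,\lambda G_d$ have positive mixed volume.

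Fix a generic $\xi\in\R^n$. Consider the $d$-dimensional faces $G'=\sum_jG_j'$ of $G$ whose normal cones with respect to $G$ meet $\xi+E$. They are mapped injectively by $\lambda$, and their images form a coherent subdivision of $\lambda G$ \cite{BS}. This depends only on the normal fan. Hence, for all $t_j>0$,
\[
\operatorname{vol}\lambda\Bigl(\sum_jt_jG_j\Bigr)=\sum_{G'}\operatorname{vol}\lambda\Bigl(\sum_jt_jG'_j\Bigr).
\]
Comparing the coefficients of $t_1\cdots t_d$, we find such a face $G'$ whose summands have positive mixed volume. Its normal cone $\tau$ with respect to $\sum_jP_j$ is a facet of $\Sigma(P_1,\dots,P_d)$, and it contains $\rho$. As $\lambda$ is injective on $G'$, we have $\tau_\R+E=\R^n$. By \eqref{eq:real}, $\tau$ is transversal to $L$. Thus $S$ is contained in the real locus. \qed

\section{Two lemmas on tropical varieties}\label{sec:trop}

The first lemma says that a transversal intersection survives an arbitrary translation, with a linear bound. We use sup norms on $\Gamma^m$.

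\begin{lemma}\label{lem:slide}
Let $Q\subset\R^m$ be a real subspace and $L\subset\C^m$ a complex subspace of dimension $d$. Assume that $E=Q+\re L$ satisfies \eqref{eq:real}. Let $\Pi\subset\Gamma^m$ be a $Q$-invariant finite union of polyhedra, whose local fans are of pure dimension $m-d$ and balanced with positive weights. Let $\Pi^+$ be the union of the facets whose directions are transversal to $L$. Then there is $C\in\R$ such that, for all $\sigma\in\Pi^+$ and $e\in\Gamma^m$, some $\ell\in L\otimes_\R\Gamma$ satisfies
\[
\sigma+e+\re\ell\in\Pi^+\qquad\text{and}\qquad|\ell|\leq C|e|.
\]
\end{lemma}

\begin{proof}
The direction space of every facet contains $Q$, and $\Pi^+$ is $Q$-invariant. Pass to the quotient by $Q$, and let $\phi\colon\R^m/Q\to\R^m/E$ be the projection. By \eqref{eq:real}, a facet is transversal exactly when $\phi$ is bijective on its direction space. It suffices to find $\tilde\sigma\in\Pi^+$ with $\phi(\tilde\sigma-\sigma)=\phi(e)$ and $|\tilde\sigma-\sigma|\leq C|e|$.

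Let $\Lambda$ be a local fan at a point of $\Pi^+$. We claim that $\phi(\Lambda^+)$ is the whole target. Otherwise its boundary has codimension one. A generic boundary point lies in the image of the relative interior of a codimension-one face $\rho$ of a transversal facet. By balancing at $\rho$, another facet containing $\rho$ is mapped to the opposite side of the hyperplane $\phi(\rho_\R)$. That facet is transversal too. So the point is not on the boundary, which proves the claim.

Choose $C$ bounding the inverses of $\phi$ on the transversal facets. By moving along one coordinate of the target at a time, and enlarging $C$ at the end, we may assume that $\phi(e)=a\epsilon$. Here $a\geq0$ is in $\Gamma$, and $\pm\epsilon$ is a coordinate vector. Consider the set of $t\in[0,a]$ for which some $\tilde\sigma\in\Pi^+$ satisfies $\phi(\tilde\sigma-\sigma)=t\epsilon$ and $|\tilde\sigma-\sigma|\leq Ct$. It contains $0$ and is a projection of a finite union of polyhedra, so it has a largest element. By the claim, applied at the corresponding $\tilde\sigma$, that element is $a$.
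\end{proof}

The second lemma is a version of the description of generic intersections by stable intersections \cite{OP}, \cite[\S3.6]{MS}. Write $w=(w',w'')\in T'\times T''$, where $T'$ has dimension $k$, and put $B_\R=\R^k\times\{0\}$. Let $F\subset K$ be a trivially valued subfield. Call $b\in T''(K)$ a \emph{Gauss point} over $F$ if every nonzero Laurent polynomial $f=\sum c_m(w'')^m$ over $F$ satisfies
\[
v(f(b))=\max_{c_m\neq0}\langle m,v(b)\rangle .
\]

\begin{lemma}\label{lem:fibre}
Let $W\subset T$ be of pure dimension and defined over $F$. Let $b$ be a Gauss point, and let $W_b\subset T'$ be the fibre over $b$. Then $\sigma'\in\Trop W_b$ if and only if $(\sigma',v(b))$ lies in a facet $\tau$ of $\Sigma(W)$ with $\tau_\R+B_\R=\R^n$.
\end{lemma}

\begin{proof}
By (T3), the condition $\sigma'\in\Trop W_b$ is unchanged if we replace $b$ by another Gauss point with the same valuation, possibly in an algebraically closed valued extension of $K$. Choose $g=(g',g'')\in T(K)$ with $v(g)=(\sigma',v(b))$, and put $\overline W=\red(g^{-1}W)$. In an extension of $K$, take a tuple $\theta$ of units whose residues $\bar\theta$ are algebraically independent over the residue field of $K$. Then $g''\theta$ is a Gauss point.

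If $\sigma'\in\Trop W_{g''\theta}$, then $\overline W$ has a point over $\bar\theta$, so it dominates $T''$. Conversely, if $\overline W$ dominates $T''$, then it has a point over $\bar\theta$. This point lifts to a point $(w',\theta^*)$ of $g^{-1}W$, and $g''\theta^*$ is again a Gauss point. Hence $\sigma'\in\Trop W_b$ if and only if $\overline W$ dominates $T''$. This happens if and only if some facet of $\Sigma(\overline W)$ has full-dimensional image in $\R^n/B_\R$. By (T2), $\Sigma(\overline W)$ is the local fan of $\Sigma(W)$ at $v(g)$.
\end{proof}

\section{Lifting the real locus to solutions}\label{sec:lift}

Throughout this section we assume the hypotheses of Theorem~\ref{thm:lift}. Fix a countable algebraically closed field $F_0\subset\C$ over which $V$, and hence $X$ and $X_0$, are defined.

\subsection{A chart at infinity}

Split $Y(X_0,\Sigma)$ according to the cone whose relative interior contains $\re p$, and apply Lemma~\ref{lem:real} to a Zariski dense piece. We obtain a point $p\in X_0$ generic over $F_0$, a cone $\rho\in\Sigma$ with $\re p$ in its relative interior, and spaces $M\subset L=T_pX_0$ as in the lemma. Some facet containing $\rho$ is transversal to $L$.

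Let $B$ be the smallest rational subspace containing $X_0$. After a change of coordinates in $GL_n(\Z)$, we have $B=\C^k\times\{0\}$. Write $z=(z',z'')$ and $w=(w',w'')$ accordingly. Since $X_0$ is a cone, $p\in L$. Since $p$ is generic, no proper rational subspace of $B$ contains $L$. Put
\[
Q=\rho_\R\cap B_\R,\qquad E=Q+\re L\subset B_\R .
\]
Then $Q$ is rational and contains $\re M$, so \eqref{eq:real} holds.

Choose a set $z_I$ of $d$ coordinates that are independent on $L$, and use them as coordinates on $L$. Consider the normalization of the closure of $\{(\varepsilon x,\varepsilon):x\in X,\ \varepsilon\neq0\}$ in $\C^n\times\C$. A point above $(p,0)$ is generic, over $F_0$, on a component of the divisor $\varepsilon=0$. So the normalization is smooth there, with local coordinates $(t,s)$ in which $t=\varepsilon x_I-p_I$ and $\varepsilon=s^q$. We regard $t$ as a point of $L$, and write $\Phi(t,s)=\varepsilon x$. Then $\Phi$ is holomorphic near $(0,0)$, and
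\[
\Phi(t,0)=p+t+O(|t|^2),\qquad s^{-q}\Phi(t,s)\in X\quad(s\neq0).
\]
By genericity, every nonzero $c\in F_0(X)$ pulls back to an integer power of $s$ times a unit. Substituting $s^2$ for $s$, we may assume that $q\geq2$.

Now fix an infinitesimal $s>0$, and put
\[
R=s^{-q},\qquad x(u)=R\,\Phi(u/R,s),\qquad b(u)=\exp x''(u).
\]
Here $u\in\ns L$ and $u=O(Rs)$. Note that $1/s=O(Rs)$. In this range,
\begin{equation}\label{eq:chart}
x(0)=Rp+O(Rs),\qquad x(u+\ell)=x(u)+\ell+O(s|\ell|).
\end{equation}
In particular $x''(u+\ell)=x''(u)+O(s|\ell|)$. For nonzero $c\in F_0(X)$ we also have
\begin{equation}\label{eq:rational}
\log|c(x(u))|=O(\log R),\qquad c(x(u))/c(x(0))\approx1 .
\end{equation}
Since $x_I(u)=Rp_I+u_I$, the partial derivatives in $u$ are induced by the derivations $\partial/\partial z_i$, $i\in I$, of $F_0(X)$.

\subsection{Choice of a centre}

We look for a point at which $\re x(u)$ is close to a transversal facet, and near which the slowly varying exponentials $b(u)$ are generic in a quantitative sense. Put $r=s^{-1/2}$. For a nonzero Laurent polynomial $f=\sum c_m(w'')^m$ over $F_0(X)$, put
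\[
g_f(u)=\sum_mc_m(x(u))\,e^{\langle m,x''(u)\rangle}.
\]

\begin{lemma}\label{lem:centre}
There is $u_2=O(Rs)$ such that $\re x(u_2)$ is at finite distance from $\Sigma_\rho^+$, and such that, for every $f$ as above,
\begin{itemize}
\item[(i)] $\log|g_f(u_2)|=\max_{c_m\neq0}\langle m,\re x''(u_2)\rangle+O(\log R)$;
\item[(ii)] $g_f(u)/g_f(u_2)\approx1$ whenever $u-u_2=o(r)$.
\end{itemize}
\end{lemma}

\begin{proof}
The point $R\re p$ lies in $\Sigma_\rho^+$, and it differs from $\re x(0)$ by $O(Rs)$. Suppose that $\re x(u)=\sigma+e$ with $\sigma\in\Sigma_\rho^+$. By Lemma~\ref{lem:slide} with $\Gamma=\ns\R$, and by \eqref{eq:chart}, there is $\ell=O(|e|)$ such that $\re x(u+\ell)$ is within $O(s|e|)$ of $\Sigma_\rho^+$. After $q-1$ such steps we reach $u_1=O(Rs)$ with $\re x(u_1)$ at finite distance from $\Sigma_\rho^+$.

Fix $f$. Let $\mathcal M$ be the largest modulus of a term of $g_f$ at $u_1$, and write $g_f(u_1+u)=\sum_\alpha g_\alpha u^\alpha$. By \eqref{eq:chart} and \eqref{eq:rational}, each term of $g_f$ changes by a bounded factor on the polydisc $|u-u_1|\leq1/s$. Cauchy's estimates give
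\begin{equation}\label{eq:upper}
|g_\alpha|\leq C\mathcal M\,s^{|\alpha|}
\end{equation}
with a standard constant $C$.

For a lower bound we use a Wronskian argument of a kind familiar from transcendence theory. The lines $F_0(X)e^{\langle m,z''\rangle}$ are simple modules over the ring of linear differential operators of $F_0(X)$. They are pairwise non-isomorphic. Indeed, an isomorphism would give $d\langle m,z''\rangle=dc/c$ for some $m\neq0$ and $c\in F_0(X)^*$. As $X$ is free, $\langle m,z''\rangle$ is nonconstant, so its differential has a pole of order at least two on a normal projective model of $X$. But $dc/c$ has only simple poles.

Consequently, the submodule generated by $\sum_mc_me^{\langle m,z''\rangle}$ contains each of its terms. In other words, each term of $g_f$ is a linear combination of finitely many derivatives of $g_f$, with coefficients in $F_0(X)$. By \eqref{eq:rational}, there are a standard $N$ and a standard $\alpha$ with $|g_\alpha|\geq s^N\mathcal M$.

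Let $A$ be the largest modulus of a Taylor coefficient of $\zeta\mapsto g_f(u_1+r\zeta)$. Then $s^N\mathcal M\leq A\leq C\mathcal M$. By \eqref{eq:upper}, for finite $\zeta$, the terms of degree greater than $2N+1$ contribute $O(s^{N+1}\mathcal M)=o(A)$. Hence there is a nonzero standard polynomial $G_f$ on $L$ such that
\[
g_f(u_1+r\zeta)/A\approx G_f(\zeta)\qquad\text{for all finite }\zeta .
\]

There are countably many $f$, and $L=M\oplus iM$. So some standard $\nu\in M$ satisfies $G_f(\nu)\neq0$ for all $f$. Put $u_2=u_1+r\nu$. Then (i) and (ii) hold. Moreover,
\[
\re x(u_2)=\re x(u_1)+r\re\nu+o(1).
\]
Since $\re\nu\in Q$ and $\Sigma_\rho^+$ is $Q$-invariant, this point is still at finite distance from $\Sigma_\rho^+$.
\end{proof}

\subsection{A limit of the fibres}

Put $a=x(u_2)$. By Lemma~\ref{lem:centre}, for $u-u_2=o(r)$ the point $(x(u),b(u))$ of $X\times T''$ is generic over $F_0$. Let $Z_u\subset T'$ be the fibre of $V$ over this point. A facet $\tau$ transversal to $L$ satisfies $\tau_\R+B_\R=\R^n$, because $L\subset B$. So $V$ dominates $X\times T''$, and $Z_u$ has pure dimension $k-d$.

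\begin{lemma}\label{lem:limit}
There are $\ell\in\ns L$ with $\ell=O(\log R)$, and a complex variety $\overline Z\subset T'$ of pure dimension $k-d$, such that $\Sigma(\overline Z)$ has a facet transversal to $L$ in $B$, and
\[
\red_0\bigl(e^{-a'-\ell}Z_u\bigr)=\overline Z\qquad\text{whenever }u-u_2=o(r).
\]
\end{lemma}

\begin{proof}
We begin with the valuation $v_1$. It is trivial on $F_0(a)$, by \eqref{eq:rational}, and $b(u_2)$ is a Gauss point over this field, by Lemma~\ref{lem:centre}(i). The point $v_1(e^a)$ is the class of $\re a=R\re p+O(Rs)$. Near it, $\Sigma$ coincides with $\Sigma_\rho$. Hence the local fan $\Lambda$ of $\Sigma$ at this point is $Q$-invariant. It has a transversal facet, by Lemma~\ref{lem:centre}.

Put $Z_1=\red_1(e^{-a'}Z_{u_2})$. Lemma~\ref{lem:fibre}, applied to $W=V_a$, and (T2) give
\[
\Sigma(Z_1)=\bigcup\bigl\{\tau\cap B_\R:\ \tau\text{ a facet of }\Lambda,\ \tau_\R+B_\R=\R^n\bigr\}.
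\]
This set is $Q$-invariant and contains $\Lambda^+\cap B_\R$. By Lemma~\ref{lem:slide}, $\Lambda^++E=\R^n$. Since $E\subset B_\R$, it follows that $\Sigma(Z_1)+E=B_\R$. By \eqref{eq:real}, some facet of $\Sigma(Z_1)$ is therefore transversal to $L$ in $B$.

The $Q$-invariance of $\Sigma(Z_1)$ shows that the image of $Z_1$ modulo the subtorus with Lie algebra $Q_\C$ has dimension $k-d-\dim Q$. As $Z_1$ has pure dimension $k-d$, it is invariant under that subtorus.

Now let $\Pi$ be the tropicalization of $Z_1$ for the induced valuation, with value group $H_1/H_0$. It is $Q$-invariant, and by (T1) it has a transversal facet. Apply Lemma~\ref{lem:slide} in $\R^k$, with any $\sigma\in\Pi^+$ and $e=-\sigma$. We get $\ell\in\ns L$ with $\ell=O(\log R)$, such that the class of $\re\ell$ lies in $\Pi^+$. By (T2), the variety $\overline Z=\red_0(e^{-a'-\ell}Z_{u_2})$ has pure dimension $k-d$, and its fan has a transversal facet.

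It remains to vary $u$. The closure in $\PP^k$ of the generic fibre of $V\to X\times T''$ has a Chow form whose nonzero coefficients are Laurent polynomials $f_j$ over $F_0(X)$. So the Chow form of the closure of $e^{-a'-\ell}Z_u$ has coefficients $\chi_j\,g_{f_j}(u)$. Here $\chi_j$ is the value of a character at $e^{a'+\ell}$, and does not depend on $u$. By Lemma~\ref{lem:centre}(ii), the standard part of this point of the Chow variety is independent of $u$. The support of a cycle depends continuously on its Chow point, so the reduction is independent of $u$ as well.
\end{proof}

\subsubsection*{Proof of Theorem~\ref{thm:lift}}

We first show that $V\cap\G\neq\varnothing$. By Theorem~\ref{thm:Gal}, the function $w'-e^\zeta$ has an isolated zero $(\zeta_0,w_0)$ on $L\times\overline Z$. Choose a small standard ball $\Omega$ centred at this point, with closure in $L\times T'$. Choose a standard $\delta>0$ such that $|w'-e^\zeta|\geq2\delta$ on $(L\times\overline Z)\cap\partial\Omega$.

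For finite $\zeta$, put $u(\zeta)=u_2+\ell+\zeta$. Then $u(\zeta)-u_2=O(\log R)=o(r)$. Define
\[
\mathcal Z=\bigl\{(\zeta,w')\in\ns\overline\Omega:\ e^{a'+\ell}w'\in Z_{u(\zeta)}\bigr\},\qquad
\Theta(\zeta,w')=w'-\exp\bigl(x'(u(\zeta))-a'-\ell\bigr).
\]
The set $\mathcal Z$ is the preimage of $V$ under a holomorphic map into the manifold $X_{\mathrm{reg}}\times T$, in which $V$ has codimension $d$. So $\mathcal Z\cap\ns\Omega$ is analytic, of dimension at least $(d+k)-d=k$ at each of its points.

By Lemma~\ref{lem:limit}, the standard part of every point of $\mathcal Z$ lies in $L\times\overline Z$, and some point of $\mathcal Z$ has standard part $(\zeta_0,w_0)$. By \eqref{eq:chart}, $\Theta\approx w'-e^\zeta$. Thus $\mathcal Z\cap\{|\Theta|<\delta\}$ is nonempty, and $\Theta$ maps it properly to the ball of radius $\delta$ in $\ns\C^k$. The fibres are compact analytic subsets of a ball, so they are finite. By Remmert's proper mapping theorem, the image is analytic of dimension $k$, and hence is the whole ball. A zero of $\Theta$ gives a point $u$ with $(x(u),e^{x(u)})\in\ns V$. By transfer, $V\cap\G\neq\varnothing$.

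For density, let $h$ be a nonzero regular function on $V$, and put
\[
\widetilde V=\{(z,z_{n+1},w,w_{n+1}):\ (z,w)\in V,\ w_{n+1}=h(z,w)\neq0\}.
\]
This variety has dimension $n+1$. Its base $X\times\C$ is free, and $X_0\times\C$ is a component of the cone at infinity of that base. Its fan $\widetilde\Sigma$ projects onto $\Sigma$, and has the same dimension. So each facet $\tau$ of $\Sigma$ is covered by the images of facets of $\widetilde\Sigma$ whose spans project isomorphically onto $\tau_\R$. If $\tau$ is transversal to a subspace $L$, these facets are transversal to $L\times\C$. Hence $Y(X_0\times\C,\widetilde\Sigma)$ contains a real line over each point of $Y(X_0,\Sigma)$, and is Zariski dense. By the first part, $\widetilde V$ meets the graph of the exponential. This gives a point of $V\cap\G$ at which $h\neq0$. \qed

\section{Applications to exponential equations}

Suppose that the support of a fan $\Delta$ is contained in the union of the supports of finitely many fans $\Sigma_i$, all of pure dimension $n-d$. Then each facet of $\Delta$ is covered by facets of the $\Sigma_i$ that have the same span. Therefore
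\begin{equation}\label{eq:union}
Y(X_0,\Delta)\subset\bigcup_iY(X_0,\Sigma_i).
\end{equation}

\subsubsection*{Proof of Theorem~\ref{thm:main}}
Since $X$ is free, $d\geq1$. Let $X_0$ be any component of its cone at infinity. By Proposition~\ref{prop:dense} and \eqref{eq:union}, $Y(X_0,\Sigma)$ is Zariski dense in $X_0$. Now apply Theorem~\ref{thm:lift}. \qed

\subsubsection*{Proof of Corollary~\ref{cor:cases}}
For an $n$-dimensional polytope $P$, the fan $\Sigma(P,\dots,P)$ is the $(n-d)$-skeleton of the normal fan of $P$.

In case (i), the closure of $V_x$ meets every coordinate subspace of dimension $d$, necessarily in its open torus orbit. By Tevelev's lemma \cite[\S6.3]{MS}, $\Sigma$ meets the relative interior of every $(n-d)$-dimensional cone of the fan of $\PP^n$, and of no larger cone. Being balanced, $\Sigma$ contains all these $(n-d)$-dimensional cones. So the fibres are ample, with all $P_j$ equal to the standard simplex.

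In case (ii), the rays $\R_{\geq0}\sigma_i$ of $\Sigma$ span $\R^n$. By balancing, they span it positively. Hence $P=\{m:\langle m,\sigma_i\rangle\leq1\text{ for all }i\}$ is an $n$-dimensional polytope. Every ray of its normal fan is a ray of $\Sigma$, so the fibres are again ample. \qed

\subsubsection*{Proof of Corollary~\ref{cor:systems}}
Let $P_j$ be the convex hull of $A_j$. By \cite[\S4.6]{MS}, there is a dense Zariski open set $\mathcal U$ of coefficients for which the equations $\sum_ma_{jm}w^m=0$ define a variety of pure codimension $d$ in $T$, with fan $\Sigma(P_1,\dots,P_d)$.

Let $D$ be the $d$-dimensional domain of $p$. The closure $X$ of $p(D)$ is free, of dimension $d$. Consider the components of the solution set of $\sum_ma_{jm}(t)w^m=0$, $j=1,\dots,d$, in $D\times T$ that dominate $D$. Let $V_i$ be the closures of their images under $(t,w)\mapsto(p(t),w)$. Each $V_i$ has dimension $n$ and base $X$, and the fans $\Sigma_i$ of their generic fibres cover $\Sigma(P_1,\dots,P_d)$.

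By Proposition~\ref{prop:dense} and \eqref{eq:union}, some $Y(X_0,\Sigma_i)$ is Zariski dense. So $V_i\cap\G$ is Zariski dense in $V_i$, by Theorem~\ref{thm:lift}. For every dense Zariski open $D'\subset D$, the part of the corresponding component over $D'$ has an image that contains a dense Zariski open subset of $V_i$. Hence the system has a solution in $D'$. \qed

\begin{remark}
Theorem~\ref{thm:lift} also applies to fibres that are not ample. Suppose that $X$ is free, that the real points of $X_0$ are Zariski dense in it, and that $X_0$ dominates $\C^n/\tau_\C$ for some facet $\tau$ of $\Sigma$. For a generic real point $p$ of $X_0$, the point $ip$ belongs to $Y(X_0,\Sigma)$. So $V\cap\G$ is Zariski dense in $V$.
\end{remark}

\begin{example}
Let each $A_j$ be the set of vertices of the standard simplex. By the proof of Corollary~\ref{cor:cases}(i), we can take for $\mathcal U$ the set of $d\times(n+1)$ matrices whose maximal minors are all nonzero. For instance, let $p_0=0$ and
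\[
(p_1,\dots,p_5)=(t_1,\ t_2,\ t_3,\ t_1t_2t_3,\ t_1^2+it_2^3+t_3^5).
\]
Then the system
\[
\sum_{l=0}^5(t_1+l)^j\,e^{p_l(t)}=0,\qquad j=0,1,2,
\]
has a Zariski dense set of solutions in $\C^3$, because the minors are Vandermonde determinants. Here $n=5$, $d=3$, and the base is not linear.
\end{example}

\end{document}
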